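\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,latexsym,amssymb}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Var}{{\rm Var\,}}
\newcommand{\rb}{{\mathrm b}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\pf}{\noindent{\bf Proof\,\,}}
\newcommand{\done}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{ass}{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title{Curvature and Cube Root Behavior in a Non-Integrable Lattice Last-Passage Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The exponents $1/3$ and $2/3$ behind the Airy processes are expected to hold for lattice last-passage percolation with general i.i.d.\ weights, where neither the equilibrium measures nor the limit shape are known. We prove them for the solid-on-solid model, in a dense and uncountable set of directions, for a general class of weights with an exponential type tail. The upper and lower bounds match up to constants, and nothing is assumed about the limit shape. The main step is to show that the curvature of the limit shape is a doubling measure. This follows from a uniformly parabolic inequality for the time constants of cylinders, in which the circumference plays the role of time. We also show that local increments are diffusive in every direction.
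\end{abstract}

\section{Introduction and Main Results}
Planar last-passage percolation (LPP) is expected to obey the same scaling laws for all light-tailed i.i.d.\ weights. Over a distance $n$, the passage time should fluctuate on the scale $n^{1/3}$ and the geodesic should wander on the scale $n^{2/3}$. At shorter range the spatial increments should be diffusive. Huse and Henley \cite{HuHe} observed these exponents numerically in a solid-on-solid model for a domain wall, and they were explained heuristically in \cite{HuHeFi,KaPaZh}. For solvable models they are theorems \cite{BaDeJo,Jo}, and the local Brownian behavior of the limiting Airy processes is well understood \cite{CaPi,CoHa,Pi,SaVi,TaSa}.

The coupling method \cite{BaCaSe,CaGr} reaches the exponents without determinantal formulas, and Pimentel \cite{Pi} used it to transfer Brownian local behavior from equilibrium to general profiles. It needs two inputs: an equilibrium with independent increments, and a limit shape whose curvature is bounded above and below. Cator and Pimentel \cite{CaPi0} suggested that Busemann functions could lead to cube root behavior for general weights, but on the lattice both inputs are missing.

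What is known for general weights is much weaker. In lattice first-passage percolation there is the variance bound $n/\log n$ \cite{BeKaSc}. Relations between the exponents hold under curvature hypotheses \cite{NePi}, or if the exponents exist in a strong sense \cite{Ch}. Better fluctuation bounds were obtained in \cite{ArBo,BaSiSl} for rotationally invariant models, where the shape is known by symmetry. Recently, strict convexity and differentiability of the shape were proved for exponential first-passage percolation \cite{Op}, and differentiability for the corner growth model \cite{JaRaSe}. These properties do not give the quadratic curvature that is needed to identify the exponents.

In this paper we find substitutes for both inputs in the solid-on-solid model. We cut the environment along a competition interface \cite{FePi}, and add or remove one site in each row. In the plane, this shows that increments are diffusive. On a cylinder, it shows that the time constant evolves with the circumference like a solution of a heat equation, which forces the limit shape to be curved. As far as we know, Theorem \ref{cube} is the first unconditional determination of the exponents $1/3$ and $2/3$ in a lattice model with i.i.d.\ weights and no explicit equilibrium.

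\subsection{The model and its limit shape}
Fix $J>0$ and let $\{\omega(x,t):x\in\ZZ,\,t\geq1\}$ be i.i.d.\ positive weights with distribution function $F$. Write $\bar F=1-F$.

\begin{ass}\label{weights}
The weights have a density $f$ that is positive on $(0,\infty)$, and there is $A\geq1$ such that, for all $w>0$,
$$f(w+r)\geq f(w)/A\ \mbox{ for }r\in[0,1]\,,\qquad\mbox{and}\qquad\bar F(w+A)\leq\bar F(w)/2\,.$$
\end{ass}

This assumption is in force throughout. It holds for exponential laws, for gamma laws of shape at least $1$, for their finite mixtures, and for every density within constant factors of one of these.

A path is a sequence $\pi=(\pi_1,\dots,\pi_n)\in\ZZ^n$, which visits the site $(\pi_t,t)$ of row $t$. Its passage time, and the point-to-point last-passage time, are
$$\omega(\pi):=\sum_{t=1}^n\omega(\pi_t,t)-J\sum_{t=2}^n|\pi_t-\pi_{t-1}|\,,\qquad L_n(x,y):=\max_{\pi_1=x,\ \pi_n=y}\omega(\pi)\,.$$
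For a slope $\rho\in(-J,J)$, the point-to-line time is
$$H_n^\rho(x):=\max_y\left\{L_n(x,y)+\rho(y-x)\right\}\,.$$
We denote its exit point, the maximizing $y$, by $Z_n^\rho(x)$, and we omit $x$ when $x=0$. By superadditivity the limit
$$g(\rho):=\lim_{n\to\infty}\frac{\E H_n^\rho}{n}=\sup_n\frac{\E H_n^\rho}{n}$$
exists. It is a convex function, dual to the limit shape. Let $\mu:=g''$ be its curvature measure, and put $B(\rho,\delta):=[\rho-\delta,\rho+\delta]$.

\begin{thm}\label{curv}
The function $g$ is continuously differentiable and strictly convex, and $g'$ maps $(-J,J)$ onto $\R$. For every compact interval $I\subset(-J,J)$ there are $C,\delta_0>0$ such that
$$\mu\left(B(\rho,2\delta)\right)\leq C\mu\left(B(\rho,\delta)\right)\,,\quad\mbox{for all }\rho\in I\mbox{ and }0<\delta\leq\delta_0\,.$$
\end{thm}

\subsection{Fluctuation exponents}
Each direction $v\in\R$ now corresponds to a unique slope $\rho$, through $v=g'(\rho)$. Set $\gamma(v):=g(\rho)-\rho v$. For large $n$, define the scale $\sigma_n(\rho):=1/\delta$ by the equation
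\begin{equation}\label{scale}
n\,\delta^2\,\mu\left(B(\rho,\delta)\right)=1\,.
\end{equation}

\begin{thm}\label{fluct}
Let $I\subset(-J,J)$ be compact and let $p\geq1$. There are $c,C>0$ such that, for all large $n$ and all $\rho\in I$, with $v=g'(\rho)$ and $\sigma=\sigma_n(\rho)$,
$$\left\|L_n(0,\lfloor nv\rfloor)-n\gamma(v)\right\|_p\leq C\sigma\,,\quad\left\|H_n^\rho-ng(\rho)\right\|_p\leq C\sigma\,,\quad\left\|Z_n^\rho-nv\right\|_p\leq C\sigma^2\,,$$
and
$$\Var L_n(0,\lfloor nv\rfloor)\geq c\sigma^2\,,\qquad\Var H_n^\rho\geq c\sigma^2\,,\qquad\inf_{y}\E|Z_n^\rho-y|\geq c\sigma^2\,.$$
\end{thm}

The doubling property produces slopes at which $\sigma_n$ has exact order $n^{1/3}$. This gives our main result. Here $\asymp$ means that the ratio stays between two positive constants for large $n$.

\begin{thm}\label{cube}
Every nonempty open interval contains uncountably many directions $v=g'(\rho)$ such that
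$$\Var L_n(0,\lfloor nv\rfloor)\asymp n^{2/3}\,,\qquad\Var H_n^\rho\asymp n^{2/3}\,,\qquad\E|Z_n^\rho-nv|\asymp n^{2/3}\,.$$
The three lower bounds hold for Lebesgue almost every $v$. Moreover, for every nondegenerate compact interval $I\subset(-J,J)$,
$$\int_I\left(\Var H_n^\rho\right)^{3/2}d\rho\asymp n\,.$$
\end{thm}

\subsection{Local fluctuations}
Given a boundary profile $\rb:\ZZ\to\R\cup\{-\infty\}$ on row $n$, possibly random, define
$$L_n^\rb(x):=\max_y\left\{L_n(x,y)+\rb(y)\right\}\,.$$
We only consider profiles for which a largest maximizer $Z_n^\rb(x)$ exists. Fix $\rho$ and integers $z_n\to\infty$ with $z_n/\sigma_n(\rho)^2\to0$. For a sequence of profiles $\rb=\rb_n$, set
$$\Delta_n^\rb(u):=\frac{L_n^\rb(\lfloor uz_n\rfloor)-L_n^\rb(0)-\rho\lfloor uz_n\rfloor}{\sqrt{z_n}}\,,\quad u\in[0,1]\,.$$
The next condition is the analog of the exit point assumption in \cite{Pi}. It holds for the narrow wedge at $\lfloor nv\rfloor$ and, by Theorem \ref{fluct}, for the flat profile $\rb(y)=\rho y$.

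\begin{ass}\label{exit}
The sequences $(Z_n^\rb(0)-nv)/\sigma_n(\rho)^2$ and $(Z_n^\rb(z_n)-nv)/\sigma_n(\rho)^2$ are tight.
\end{ass}

\begin{thm}\label{local}
Under Assumption \ref{exit}, the uniform distance between $\Delta_n^\rb$ and the corresponding process for the flat profile tends to $0$ in probability. The sequence $\Delta_n^\rb$ is tight. Every limit point $\Delta$ is continuous and centered, and for $p\geq2$,
$$c\,|u-u'|^{1/2}\leq\|\Delta(u)-\Delta(u')\|_p\leq C_p\,|u-u'|^{1/2}\,.$$
\end{thm}

\begin{rem}
One expects that $\Delta$ is a Brownian motion and that Theorem \ref{cube} holds in every direction. We prove neither. Uniform parabolicity alone does not exclude singular curvature at a fixed time \cite{FaKe}. The proof also uses the linear cost of horizontal steps, so it does not cover the corner growth model.
\end{rem}

\section{Competition Interfaces and Two Couplings}
From now on slopes lie in a compact interval $I\subset(-J,J)$, which we enlarge slightly when needed. The positive constants $c,C$ may depend on $I$, $J$, $F$ and the order $p$ of a norm. Put
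$$a(d):=\rho d-J|d|\,,\qquad W(\pi):=\sum_{t=1}^n\omega(\pi_t,t)+\sum_{t=2}^na(\pi_t-\pi_{t-1})\,,$$
so that $H_n^\rho(x)$ is the largest weight $W(\pi)$ of a path from $x$. The weights have an exponential moment, and so for some $\kappa>0$,
\begin{equation}\label{crude}
\sum_{\pi:\,\pi_1=0}\E e^{\kappa W(\pi)}\leq C^n\,.
\end{equation}
Hence only finitely many paths from a given site have weight above a given level, and $\|H_n^\rho\|_p\leq Cn$. The optimal path is a.s.\ unique. Choosing steps greedily gives $g(\rho)\geq\E\max_d\{\omega(d,1)+a(d)\}$, and therefore
\begin{equation}\label{blow}
g(\rho)\to\infty\quad\mbox{as }|\rho|\to J\,.
\end{equation}
By Assumption \ref{weights}, raising a weight by a bounded amount decreases its density by at most a bounded factor. In particular, for $r\geq0$ and all real $w$,
\begin{equation}\label{tail}
\bar F(w)+f(w)\leq C_r\,\bar F(w+r)\,.
\end{equation}

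We treat two settings at once, with $n\geq2$.

\medskip\noindent{\bf The plane.} Fix $z\geq1$ and $\theta\in\R$. Admissible paths start at one of the sources $0$ and $z$, which have labels $0$ and $1$, and have a free end. Paths from $z$ receive a bonus $\theta$. The optimal weight is
$$V:=\max\{H_n^\rho(0),H_n^\rho(z)+\theta\}\,.$$
Write $X_z=X_{z,n}:=H_n^\rho(0)-H_n^\rho(z)$. Let $\cC_z$ be the event that the optimal paths from $0$ and from $z$ meet, after which they coincide.

\medskip\noindent{\bf The cylinder.} Fix $\ell\geq2$, and let the weights be $\ell$-periodic in $x$ and otherwise independent. The sources are the sites $k\ell$ of row $1$, and $k\ell$ has label $k$. Admissible paths go from a source to $(0,n)$, and $V=V(\rho)$ is their largest weight. Freeing the end changes $\E V$ by at most a constant $C_\ell$, which does not depend on $n$. The bound \eqref{crude} still holds, since a path visits each row once.

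\medskip
On the cylinder, sites of a row that differ by a multiple of $\ell$ are called copies of each other. In the plane a site is its only copy.

In both settings, let $h_t(x)$ be the best weight of a path from a source to $(x,t)$. The \emph{offer} of a site $u$ of row $t-1$ to a site $x$ of row $t$ is $o(u,x):=h_{t-1}(u)+a(x-u)$. Notice that
\begin{equation}\label{offer}
o(u,x+1)-o(u,x)=\left\{\begin{array}{ll}\rho-J&\mbox{ if }u\leq x\,,\\ \rho+J&\mbox{ if }u>x\,.\end{array}\right.
\end{equation}
The \emph{parent} of $x$ is the leftmost site that makes the best offer. By \eqref{offer} it is nondecreasing in $x$. Following parents gives the ancestral line of a site, and the site inherits the label of the source that this line reaches. Labels are nondecreasing along each row, and on the cylinder they increase by one over a period.

If $x$ and $x+1$ have different labels in a row $t\geq2$, we call them the left and right \emph{interface sites}. Up to copies, a row has at most one such pair. Its position is determined by the earlier rows.

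The \emph{geodesic} is the ancestral line of the optimal terminal site. All its sites have the same label. A \emph{contact} is an interface site on the geodesic. A \emph{neck} is a site of the geodesic such that every admissible path avoiding its copies has weight less than $V-2J$. Let $N$ be the number of contacts, and $N^\circ$ the number of contacts that are necks.

\begin{lem}\label{necks}
We have $\E N\leq C\,\E N^\circ$. In the plane, $N^\circ\leq{\bf 1}\{\cC_z,\ |X_z-\theta|\leq2J\}$. On the cylinder, for $\ell$ large and $s=4J/\ell$,
$$2JN^\circ\leq V(\rho+s)+V(\rho-s)-2V(\rho)\,.$$
\end{lem}

\pf Let $x$ be the left (or right) interface site of row $t$, and condition on all weights except $\omega(x,t)$. Since $x$ is determined by the earlier rows, this weight has law $F$. There is a threshold $\tau\geq-\infty$ such that the geodesic visits a copy of $x$ only if $\omega(x,t)\geq\tau$, and has a neck there if $\omega(x,t)>\tau+2J$. The first claim follows from \eqref{tail}.

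Now let $(x,t)$ be a contact, and let $u'$ be the parent of the other site of the interface pair. By \eqref{offer}, the offer of $u'$ to $x$ is within $2J$ of the best one. Follow the ancestral line of $u'$, step to $x$, and continue along the geodesic. This \emph{rival path} has weight at least $V-2J$, so it visits a copy of every neck. Before row $t$, its label differs by one from that of the geodesic.

In the plane, it follows that no neck precedes a contact, and so $N^\circ\leq1$. If $N^\circ=1$, the optimal path from the other source has weight at least $V-2J$. Hence $|X_z-\theta|\leq2J$, and this path visits the neck.

On the cylinder, let $t_1<\dots<t_m$ be the rows counted by $N^\circ$, and let $t_0=1$. In row $t_{j-1}$, the rival path of $t_j$ is at distance exactly $\ell$ from the geodesic. Thus the segment of the geodesic between rows $t_{j-1}$ and $t_j$ can be replaced by one whose displacement differs by $\pm\ell$, at a cost of at most $2J$. By periodicity, any set of these replacements can be made at the same time. Use those that increase the displacement at slope $\rho+s$, and the others at slope $\rho-s$. The second difference is then at least $m(s\ell-2J)=2Jm$.
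\done

Set $\epsilon_0:=\min\{1,(J-\max_I|\rho|)/2\}$. We call a row $t\geq2$ \emph{good} if the site $(x,t)$ of the geodesic is a neck, $\omega(x,t)\geq1$, and one of the following holds:
\begin{itemize}
\item[(a)] $x$ is a left interface site;
\item[(b)] some $u'<x$ in row $t-1$, whose label exceeds that of $x$ by one, makes an offer to $x$ within $\epsilon_0$ of the best one.
\end{itemize}
Let $N^+$ be the number of good rows. Denote by $V^\pm$ the optimal weight, with a free end, when $z$ is replaced by $z\pm1$, or $\ell$ by $\ell\pm1$.

\begin{lem}\label{coupling}
We have $\E V^+\geq\E V+c\,\E N^+$. For $z\geq2$, or $\ell\geq3$, we also have $\E V^-\geq\E V-A\,\E N$.
\end{lem}

\pf We build new environments row by row. In row $1$ only the weights of the sources matter, and we keep them.

\emph{Removing a site.} Move each site $x$ of label $k$ to $x-k$, together with its weight. The only collisions are between the two sites of an interface pair. Give the merged site the weight $T(w)$, where $w$ is the larger of the two old weights and $F(T(w))=F(w)^2$. Given the earlier rows, the new row consists of independent weights with law $F$. So the new environment has the correct law.

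Since $\bar F(T(w))\leq2\bar F(w)$, Assumption \ref{weights} gives $T(w)\geq w-A$. The geodesic has a single label, so it is moved by a translation. It loses at most $A$ at each contact, which proves the second inequality.

\emph{Adding a site.} Move each site $x$ of label $k$ to $x+k$. This opens one vacancy to the right of each left interface site. Define $S(w)$ by
$$F(S(w))\,F(S(w)+2J)=F(w)\,.$$
If the left interface site had weight $w$, give it and the vacancy the weights $(w',w'')$, sampled from the law of two independent weights conditioned on $\max\{w',w''-2J\}=S(w)$. Since $S(w)$ has the law of this maximum, the new environment again has the correct law.

Clearly $S(w)\geq w$. If $w\geq1$, then $F(S(w))-F(w)\geq F(1)\bar F(S(w)+2J)$. If also $S(w)\leq w+1$, the left side is at most $C(S(w)-w)\bar F(S(w)+2J)$, by \eqref{tail}. Hence $S(w)\geq w+c$ for all $w\geq1$. Moving one site of a path by one unit costs at most $2J$. Therefore the image of any path can be adjusted so that it collects, net of this cost, at least $S(w)$ at each left interface site.

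Now construct a path backwards from the end of the geodesic. Follow parents, except in good rows where (a) fails, where we step to the site $u'$ given by (b). The ancestral line of $u'$, continued by the geodesic, has weight at least $V-\epsilon_0$, so it visits a copy of every neck. By induction and periodicity, our path visits a copy of the geodesic's site in every good row, and the construction makes sense.

Each use of (b) costs at most $\epsilon_0$ in the old environment. In the new environment, however, the step $x-u'\geq1$ is shorter by one, which gains $J-\rho\geq2\epsilon_0$. All other steps join sites with the same label and are unchanged. Each row of type (a) gains at least $c$. This proves the first inequality.
\done

We next show that good rows are at least as frequent as changes of the geodesic. The \emph{parameter} will be $\theta$ in the plane and $\rho$ on the cylinder. On the cylinder, define
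$$\Gamma_\ell:=\{J(2d/\ell-1):\ d=1,\dots,\ell-1\}\,.$$
For $\rho\notin\Gamma_\ell$, the function $a$ has a unique maximizer in each residue class modulo $\ell$. These maximizers are $\ell$ consecutive integers, and they change only at points of $\Gamma_\ell$. An optimal path is then determined by its sites modulo $\ell$.

A \emph{tie} is a value of the parameter, outside $\Gamma_\ell$ on the cylinder, at which there are exactly two optimal paths, with different sources and a common end. In the plane there is a.s.\ one tie on the event $\cC_z$, at $\theta=X_z$, and no tie otherwise.

On the cylinder, a.s.\ every $\rho\notin\Gamma_\ell$ with more than one optimal path is a tie. Indeed, two paths that differ modulo $\ell$ and have the same source have a.s.\ different weights. If three paths with distinct sources have equal weights at some $\rho$, eliminating $\rho$ gives a linear relation among their passage times with three nonzero coefficients. This relation has probability zero, because some weight is used by exactly one of the paths.

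At a tie, let the two paths merge at $(x,t)$, coming from $u<u'$. These are the only sites making the best offer to $x$, and the two paths are their ancestral lines up to row $t-1$. On the cylinder $u'<u+\ell$, because $x-u$ and $x-u'$ both maximize $a$ in their classes. Hence $u$ and $u'$ have consecutive labels, and on the cylinder $V'(\rho)$ jumps by exactly $\ell$. We call the tie \emph{left-handed} if $x\geq u$ and $x\neq u'$. Every tie is left-handed, or becomes so after reflecting space.

\begin{lem}\label{ties}
Let $m=1$ in the plane and $m=\ell$ on the cylinder. For every measurable $\zeta\geq0$, supported in $I$ in the case of the cylinder,
$$\E\sum_{\mbox{\scriptsize left-handed ties }r}\zeta(r)\leq Cm\int\zeta(r)\,\E N^+(r)\,dr\,.$$
At $\rho\in\Gamma_\ell\cap I$, the jump of $V'$ has mean at most $C\ell\,\E N^+(\rho)$.
\end{lem}

\pf Take a left-handed tie $r$ and $\epsilon\in(0,\epsilon_0)$. Raise $\omega(u,t-1)$ by $\epsilon$ and $\omega(x,t)$ by $2J+2$, and call the result $\omega'$. We claim that row $t$ is good for $(\omega',r)$.

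The labels in row $t-1$ are unchanged, $u$ is the parent of $x$, and $(x,t)$ is a neck of weight at least $1$. If $x>u'$ then (b) holds. Suppose that $u\leq x<u'$. By \eqref{offer} and $\epsilon<2J$, the site $u'$ makes a strictly better offer to $x+1$ than every site at or to the left of $x$. The same holds for sites strictly between $x$ and $u'$, since they were not raised and made strictly worse offers to $x$. Thus $x+1$ has a larger label than $x$, and (a) holds.

For a fixed pair of paths, $r$ is an affine function of $\omega$ whose derivative in $\omega(u,t-1)$ is $\pm1/m$. So the map $(\omega,\epsilon)\mapsto(\omega',r)$ has Jacobian $1/m$, and it decreases the density of the weights by at most a bounded factor.

From $(\omega',r,t)$ we recover $x$ as the site of the geodesic, $u$ as its parent, and $\epsilon$ as the margin of $u$ over the best offer from a site that is not a copy of $u$. This determines $\omega$ and the pair of paths. Hence, for each $t$, different pairs have disjoint images. Changing variables and summing over pairs and rows gives the first claim.

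At $\rho=J(2d/\ell-1)$, the optimal path is a.s.\ unique modulo $\ell$. The jump of $V'$ is $\ell$ times the number of its steps that are congruent to $d$. At such a step the best offers to $x$ come from $u=x-d$ and $u'=u+\ell$. The argument above, with $\epsilon=0$, shows that raising $\omega(x,t)$ by $2J+2$ makes the row good. This gives the second claim.
\done

Our first application is in the plane. Parts (i) and (ii) below should be compared with the exact identities between covariance and coalescence for the O'Connell--Yor polymer \cite{RaShZhZh} and the directed landscape \cite{GuQuXi}, which come from Gaussian integration by parts.

\begin{prop}\label{plane}
Let $z\geq1$ and let $p\geq2$ be even. With constants that do not depend on $n$ or $z$:
\begin{itemize}
\item[(i)] $\|X_z\|_p^2\leq C\big(1+\sum_{y=1}^z\P(\cC_y)^{2/p}\big)$, and in particular $\|X_z\|_p\leq C\sqrt z$;
\item[(ii)] $\E X_z^2\geq c\big(1+\sum_{y=1}^{z-1}\P(\cC_y)\big)$;
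\item[(iii)] for fixed $z$ and $\rho$, $\P(\cC_z)\to1$ as $n\to\infty$.
\end{itemize}
\end{prop}

\pf Let $U_z(\theta):=\E V=\E H_n^\rho+\theta+\E(X_z-\theta)_+$. Since every $X_z$ is centered,
\begin{equation}\label{moment}
\E X_{z+1}^p-\E X_z^p=p(p-1)\int\theta^{p-2}\left(U_{z+1}(\theta)-U_z(\theta)\right)d\theta\,.
\end{equation}
By Lemma \ref{coupling} these moments increase with $z$. Lemmas \ref{necks} and \ref{coupling}, with H\"older's inequality, give for $2\leq y\leq z$,
$$\E X_y^p-\E X_{y-1}^p\leq C\,\E\left[(1+|X_y|)^{p-2};\,\cC_y\right]\leq C(1+\|X_z\|_p)^{p-2}\,\P(\cC_y)^{2/p}\,.$$
Summing over $y$ proves (i), because $|X_1|\leq\omega(0,1)+\omega(1,1)+2J$.

By \eqref{moment} and Lemmas \ref{coupling} and \ref{ties}, the probability of a left-handed tie is at most $C(\E X_{z+1}^2-\E X_z^2)$. By reflection the same bound holds for the remaining ties. Since $\E X_1^2\geq\Var\omega(0,1)$, we get (ii).

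For (iii), let $\pi$ and $\pi'$ be the optimal paths from $0$ and $z$. At $\theta=X_z$ they have labels $0$ and $1$ until they meet, so $\pi_t\leq\pi_t'$. By translation invariance $\E(\pi_t'-\pi_t)=z$. Applying \eqref{crude} to doubled weights gives $\E\sum_t\omega(\pi_t,t)\leq Cn$. Let $K$ count the rows $t\geq2$ with $0<\pi_t'-\pi_t\leq R$ and $\omega(\pi_t,t)\leq R$. By Markov's inequality,
$$(n-1)\,\P(\cC_z^c)\leq\E K+n(z+C)/R\,.$$
It is enough to show that $\E K\leq C_R$.

In a row counted by $K$, the left interface site $x$ at $\theta=X_z$ lies in $[\pi_t,\pi_t')$. Raise $\omega(\pi_t,t)$ by $\epsilon\in(0,1)$, and then $\omega(x,t)$ by $(2J+1)R+2$. This makes $x$ a contact. Given $\theta$ and $t$ the operation can be undone. The earlier rows determine $x$. Once the second raise is removed, $\pi$ is the geodesic, and $\epsilon$ is its margin over the paths avoiding $(\pi_t,t)$. The change of variables in Lemma \ref{ties} now gives $\E K\leq C_R\int\E N(\theta)\,d\theta$. This integral is bounded by Lemma \ref{necks}.
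\done

On the cylinder, let $\lambda_\ell(\rho):=\lim_n\E V(\rho)/n$, which exists by superadditivity of the version with a free end. Define
$$\mu_\ell:=\lambda_\ell''\,,\qquad D_\ell:=\lambda_{\ell+1}-\lambda_\ell\,,\qquad\zeta^*(\rho):=\max_{|\rho'-\rho|\leq4J/\ell}\zeta(\rho')\,.$$

\begin{prop}\label{cylinder}
The functions $\lambda_\ell$ increase to $g$. For all large $\ell$ and all continuous $\zeta\geq0$ supported in $I$,
$$\int\zeta D_\ell\,d\rho\leq\frac{C}{\ell^2}\int\zeta^*\,d\mu_{\ell+1}\qquad\mbox{and}\qquad\frac1{\ell^2}\int\zeta\,d\mu_\ell\leq C\int\zeta^*D_\ell\,d\rho\,.$$
\end{prop}

\pf Adding a site does not decrease the weight of any ancestral line. So the mean optimal weight with a free end increases with $\ell$. For fixed $n$ it converges to $\E H_n^\rho$, because the contribution to \eqref{crude} of paths leaving $(-\ell/2,\ell/2)$ tends to zero. Hence $\lambda_\ell\leq g$. Superadditivity gives $\lim_\ell\lambda_\ell\geq\E H_n^\rho/n$ for every $n$, and so $\lambda_\ell\uparrow g$.

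Let $s=4J/(\ell+1)$. Lemmas \ref{necks} and \ref{coupling} give, as $n\to\infty$,
$$D_\ell(\rho)\leq C\left(\lambda_{\ell+1}(\rho+s)+\lambda_{\ell+1}(\rho-s)-2\lambda_{\ell+1}(\rho)\right)\leq Cs\,\mu_{\ell+1}(B(\rho,s))\,.$$
Integrating against $\zeta$ proves the first inequality.

For the second, fix $n$, write $u_\ell(\rho):=\E V(\rho)$, and put $D:=u_{\ell+1}-u_\ell+C_{\ell+1}$. Then $D\geq c\,\E N^+$ by Lemma \ref{coupling}. By Lemma \ref{ties} and reflection, the measure $u_\ell''$ is bounded by $C\ell^2D\,d\rho$ outside $\Gamma_\ell$. Its atom at $\rho\in\Gamma_\ell$ is at most $C\ell D(\rho)$.

For such a $\rho$, let $B=B(\rho,\eta/\ell)$ with $\eta<J$. These intervals are disjoint. By convexity of $u_{\ell+1}$,
$$D(\rho)\leq\frac1{|B|}\int_BD+\left(\frac1{|B|}\int_Bu_\ell-u_\ell(\rho)\right)\leq\frac{\ell}{2\eta}\int_BD+\frac\eta\ell\,u_\ell''(B)\,.$$
Taking $\eta$ to be a small constant, we absorb the last term and get $u_\ell''(B)\leq C\ell^2\int_BD$. Therefore $\int\zeta\,du_\ell''\leq C\ell^2\int\zeta^*D\,d\rho$. Divide by $n$ and let $n\to\infty$, using that second derivatives of converging convex functions converge vaguely.
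\done

\section{Curvature of the Limit Shape}
In the time variable $\tau=-1/\ell$, Proposition \ref{cylinder} is a discrete form of
$$c\,\partial_\rho^2\lambda\leq\partial_\tau\lambda\leq C\,\partial_\rho^2\lambda\,,$$
and $g$ is the value of $\lambda$ at time $0$. This agrees with the finite size correction of order $1/\ell$ predicted by Krug and Meakin \cite{KrMe}. For parabolic equations with measurable coefficients, doubling is a theorem of Safonov and Yuan \cite{SaYu}. We prove the discrete version directly, with two test functions.

\medskip\noindent{\bf Proof of Theorem \ref{curv}.\,}
By \eqref{blow}, $\mu\neq0$, so we may assume that $I$ meets the support of $\mu$. We apply Proposition \ref{cylinder} on a slightly larger interval. There $\mu_\ell\to\mu$ vaguely, the masses of the $\mu_\ell$ are bounded, and $\int D_\ell=O(\ell^{-2})$.

Fix $\rho_0\in I$ and write $x=\rho-\rho_0$. For a small $\epsilon>0$, let $0\leq\chi\leq1$ be smooth, equal to $1$ for $|x|\leq\epsilon$ and to $0$ for $|x|\geq2\epsilon$. Set
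$$\langle\phi\rangle_\ell:=\int\chi\phi\,d\mu_\ell\,,\qquad\langle\phi\rangle_\infty:=\int\chi\phi\,d\mu\,,\qquad[\phi]:=\max_{\epsilon\leq|x|\leq3\epsilon}\left(|\phi|+|\phi'|\right)\,.$$
Integration by parts gives
\begin{equation}\label{parts}
\langle\phi\rangle_{\ell+1}-\langle\phi\rangle_\ell=\int\chi\phi''D_\ell+O(\ell^{-2}[\phi])\,.
\end{equation}
We say that a smooth positive function $\zeta$ on $[-3\epsilon,3\epsilon]$ is \emph{$\ell$-slow} if it changes by a factor of at most $2$ over distance $4J/\ell$. For such functions, Proposition \ref{cylinder} gives
\begin{equation}\label{slow}
\frac{\langle\zeta\rangle_\ell}{\beta\ell^2}-O(\ell^{-2}[\zeta])\leq\int\chi\zeta D_\ell\leq\frac{\beta\langle\zeta\rangle_{\ell+1}}{\ell^2}+O(\ell^{-2}[\zeta])\,,
\end{equation}
with a constant $\beta\geq1$ that does not depend on $\epsilon$. Put $b:=12\beta^2$ and $q:=b+2$, and define
$$\Phi_\ell(x):=e^{-\beta\ell x^2}\,,\quad\Psi_\ell(x):=(1+\ell x^2)^{-q}\,,\quad m_\ell:=\langle\Phi_\ell\rangle_\ell\,,\quad M_\ell:=\langle\Psi_\ell\rangle_\ell\,.$$
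Choose $\epsilon$ so small that $9\beta\epsilon^2\leq1$ and $100J\beta\epsilon\leq1$. For large $\ell$, all the functions to which we apply \eqref{slow} are then slow.

For now we assume that
\begin{equation}\label{near}
\mu\left((\rho_0-\epsilon/2,\rho_0+\epsilon/2)\right)>0\,.
\end{equation}
This implies that $m_\ell\geq ce^{-\beta\epsilon^2\ell/4}$ for large $\ell$.

\medskip\noindent\emph{Step 1: $m_\ell$ decays at most polynomially.} With $k=\ell+1$,
$$\Phi_k''=4\beta k(1+\beta kx^2)\Phi_k-6\beta k\,\Phi_k\,.$$
In \eqref{parts}, use the lower bound of \eqref{slow} for the first term and the upper bound for the second. We get
$$\left(1+\frac b\ell\right)m_{\ell+1}\geq\left\langle(1+4\beta x^2)\Phi_{\ell+1}\right\rangle_\ell-Ce^{-\beta\epsilon^2\ell/2}\geq m_\ell-Ce^{-\beta\epsilon^2\ell/2}\,,$$
because $(1+4y)e^{-y}\geq1$ for $y\in[0,1]$. When we iterate from $\ell$ onwards, the accumulated error is $O(e^{-\beta\epsilon^2\ell/2})$. By \eqref{near} this is less than $m_\ell/2$ for large $\ell$. Hence there is $\ell_0$ such that
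\begin{equation}\label{harnack}
m_\ell\leq C(\ell'/\ell)^b\,m_{\ell'}\quad\mbox{for }\ell_0\leq\ell\leq\ell'\,,\qquad\mbox{and in particular }\ m_\ell\geq c\,\ell^{-b}\,.
\end{equation}

\medskip\noindent\emph{Step 2: $M_\ell\leq Cm_\ell$.} Since $|\Psi_{\ell+1}''|\leq C\ell\,\Psi_{\ell+1}/(1+\ell x^2)$, \eqref{parts} and \eqref{slow} give
$$M_{\ell+1}\leq\langle\Psi_{\ell+1}\rangle_\ell+\frac C\ell\left\langle\frac{\Psi_{\ell+1}}{1+\ell x^2}\right\rangle_{\ell+1}+O(\ell^{-q-1})\,.$$
Take a large constant $R$. Where $\ell x^2\geq R^2$, and for large $\ell$,
$$\Psi_{\ell+1}\leq\left(1-\frac{q-1/2}{\ell}\right)\Psi_\ell\qquad\mbox{and}\qquad\frac{C}{1+\ell x^2}\leq\frac14\,.$$
Where $\ell x^2<R^2$, we have $\Psi_{\ell+1}\leq\Psi_\ell\leq1\leq C\Phi_{\ell+1}$. Together with \eqref{harnack}, this yields
$$M_{\ell+1}\leq\left(1-\frac{b+1}\ell\right)M_\ell+\frac C\ell\,m_{\ell+1}$$
for $\ell\geq\ell_0$, after increasing $\ell_0$. Iterating and using \eqref{harnack} again,
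$$M_\ell\leq C\ell^{-b-1}+C\sum_{k=\ell_0}^{\ell}\left(\frac k\ell\right)^{b+1}\frac{m_k}k\leq Cm_\ell\,.$$

\medskip\noindent\emph{Step 3: passage to $\mu$.} Fix $\ell$. We have $\Psi_\ell''\leq C\ell\Psi_\ell$ and $\Phi_\ell''\geq-C\ell\Phi_\ell$. So for $k\geq\ell$,
\begin{eqnarray*}
(1-C\ell k^{-2})\,\langle\Psi_\ell\rangle_{k+1}&\leq&\langle\Psi_\ell\rangle_k+Ck^{-2}\ell^{1-q}\,,\\
(1+C\ell k^{-2})\,\langle\Phi_\ell\rangle_{k+1}&\geq&\langle\Phi_\ell\rangle_k-Ck^{-2}e^{-\beta\epsilon^2\ell/2}\,.
\end{eqnarray*}
The sum $\sum_{k\geq\ell}\ell k^{-2}$ is bounded. By Steps 1 and 2 we conclude that, for large $\ell$,
$$\langle\Psi_\ell\rangle_\infty\leq Cm_\ell\qquad\mbox{and}\qquad\langle\Phi_\ell\rangle_\infty\geq c\,m_\ell\,.$$
Now $\Phi_\ell/\Psi_\ell\to0$ as $\ell x^2\to\infty$. Hence there is a constant $R'$ such that
\begin{equation}\label{double}
\mu\left(B(\rho_0,R'/\sqrt\ell)\right)\geq c\,m_\ell>0\qquad\mbox{and}\qquad\mu\left(B(\rho_0,4R'/\sqrt\ell)\right)\leq Cm_\ell\,.
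\end{equation}

We have shown that every point of $I$ at distance less than $\epsilon/2$ from the support of $\mu$ belongs to the support. Since $\epsilon$ does not depend on $\rho_0$, the support contains $I$. By compactness, the lower bound on $m_\ell$ after \eqref{near} is then uniform in $\rho_0\in I$, and so are all the constants above. Thus \eqref{double} gives the doubling inequality.

The interval $B(\rho+2\delta,\delta/2)$ lies in $B(\rho,3\delta)\setminus B(\rho,\delta)$, and by doubling its mass is comparable to that of $B(\rho,\delta)$. Therefore, for some $\alpha_0\in(0,1)$ and all small $\delta\leq\delta'$,
\begin{equation}\label{growth}
c\left(\frac{\delta'}{\delta}\right)^{\alpha_0}\leq\frac{\mu(B(\rho,\delta'))}{\mu(B(\rho,\delta))}\leq C\left(\frac{\delta'}{\delta}\right)^{1/\alpha_0}\,.
\end{equation}
So $\mu$ has full support and no atoms, which means that $g$ is strictly convex and $C^1$. By \eqref{blow}, $g'$ is onto.
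\done

\section{Localization of Exit Points}
By \eqref{scale} and \eqref{growth}, we have $\sigma_n(\rho)\geq n^c$ and $\sigma_{\lfloor n/2\rfloor}(\rho)\asymp\sigma_n(\rho)$, uniformly on $I$ for large $n$. Unless stated otherwise, we now write $\sigma=\sigma_n(\rho)$, $\delta=1/\sigma$ and $v=g'(\rho)$.

\begin{lem}\label{scales}
There is $\alpha\in(0,1)$ such that, for $1\leq R\leq c\sigma$ and $\rho'=\rho\pm R\delta$,
$$cR^\alpha\left(\sigma^2+\sigma_n(\rho')^2\right)\leq n\,|g'(\rho')-v|\leq CR^{1/\alpha}\sigma^2\,.$$
\end{lem}

\pf By doubling, $E:=n|g'(\rho')-v|$ is comparable both to $n\mu(B(\rho,R\delta))$ and to $n\mu(B(\rho',R\delta))$. Since $\sigma^2=n\mu(B(\rho,\delta))$, the first comparison and \eqref{growth} give $cR^{\alpha_0}\sigma^2\leq E\leq CR^{1/\alpha_0}\sigma^2$.

Write $R\delta=R'/\sigma_n(\rho')$. The second comparison gives
$$cR^2\leq(R\delta)^2E\leq CR'^2\max\{1,R'\}^{1/\alpha_0}\,.$$
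Hence $R'\geq cR^c$, and \eqref{growth} at $\rho'$ gives $E\geq cR^{c}\sigma_n(\rho')^2$.
\done

We need two more tools. In both, $\delta>0$ is any small number. The first is
$$\Xi(y_0):=\sup_y\left\{|H_n^\rho(y)-H_n^\rho(y_0)|-\delta|y-y_0|\right\}\,.$$
Proposition \ref{plane}(i), stationarity and Kolmogorov's chaining argument give $\|\max_{|y|\leq z}|X_y|\,\|_q\leq C_q\sqrt z$ for every $q$. A union bound over the ranges $|y-y_0|\leq2^jr/\delta^2$, $j\geq0$, shows that $\P(\Xi>r/\delta)\leq C_qr^{-q/2}$ for $r\geq1$. Thus, uniformly in $n$,
\begin{equation}\label{xi}
\|\Xi(y_0)\|_p\leq C/\delta\,.
\end{equation}

The second tool is a decomposition at row $n$. For $n'>n$, let $H'$ and $\Xi'$ be defined from rows $n+1,\dots,n'$. Then $H_{n'}^\rho(x)+\rho x=L_n^\rb(x)$ for the profile
\begin{equation}\label{future}
\rb(y):=\rho y+\max_{y'}\{a(y'-y)+H'(y')\}\,.
\end{equation}
Since $a(d)+\delta|d|\leq0$, this profile satisfies
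\begin{equation}\label{futurebound}
|\rb(y)-\rho y-H'(y_0)|\leq\Xi'(y_0)+\delta|y-y_0|\,.
\end{equation}
We will also write
$$Q_\delta(y_0):=\max_y\left\{L_n(0,y)+\rho y+\delta|y-y_0|\right\}=\max_\pm\left\{H_n^{\rho\pm\delta}\mp\delta y_0\right\}\,.$$

\begin{lem}\label{upper}
We have $\|H_n^\rho-ng(\rho)\|_p\leq C\sigma$ and $\|Z_n^\rho-nv\|_p\leq C\sigma^2$. For the profile \eqref{future}, $\|Z_n^\rb(x)-x-nv\|_p\leq C\sigma^2$, uniformly in $n'$ and $x$.
\end{lem}

\pf Take $p$ even. Put $s(\rho):=\|H_n^\rho-\E H_n^\rho\|_p$ and $e(\rho):=ng(\rho)-\E H_n^\rho\geq0$.

Optimal paths that meet have the same exit point. So for any $y_0$,
\begin{equation}\label{meet}
\P(\cC_y)\leq2\,\P\left(|Z_n^\rho-y_0|\geq y/2\right)\,.
\end{equation}
As $z\to\infty$, the times $H_n^\rho(0)$ and $H_n^\rho(z)$ become independent. By Jensen's inequality and Fatou's lemma, $s(\rho)\leq\liminf_z\|X_z\|_p$. Proposition \ref{plane}(i), \eqref{meet} and Markov's inequality then give
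\begin{equation}\label{sZ}
s(\rho)^2\leq C\left(1+\|Z_n^\rho-nv\|_p\right)\,.
\end{equation}

Next we bound $e$. For any small $\delta$, \eqref{xi} and \eqref{futurebound} imply
$$\E H_{n'}^\rho-\E H_{n'-n}^\rho\leq\E Q_\delta(y_0)+C/\delta\,.$$
Averaging over $n'=2n,3n,\dots$, we may replace the left side by $ng(\rho)$. Choose the integer $y_0$ so that the means of the two terms in $Q_\delta(y_0)$ differ by at most $\delta$. This gives
$$e(\rho+\delta)+e(\rho-\delta)\leq n\delta\,\mu(B(\rho,\delta))+2s(\rho+\delta)+2s(\rho-\delta)+C/\delta\,.$$
We now return to $\delta=1/\sigma$, and use this inequality with $(\rho+\delta/2,\delta/2)$ in place of $(\rho,\delta)$. With $\bar s:=\max\{s(\rho),s(\rho\pm\delta)\}$, we obtain
\begin{equation}\label{ebound}
e(\rho)\leq C(\sigma+\bar s)\,.
\end{equation}

By definition of $Q_\delta$, we have $\delta|Z_n^\rho-nv|\leq Q_\delta(nv)-H_n^\rho$. Also,
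$$\E H_n^{\rho\pm\delta}\mp\delta nv\leq ng(\rho)+n\delta\,\mu(B(\rho,\delta))=ng(\rho)+\sigma\,.$$
Together with \eqref{ebound}, this shows that
\begin{equation}\label{Zbound}
\|Z_n^\rho-nv\|_p\leq C\sigma(\sigma+\bar s)\,.
\end{equation}

Let $r(\rho):=s(\rho)/\sigma_n(\rho)$. By \eqref{sZ}, \eqref{Zbound} and Lemma \ref{scales} with $R=1$,
$$r(\rho)^2\leq C\left(1+\max\{r(\rho),r(\rho\pm\delta)\}\right)\,.$$
Iterate this $\lceil\log n\rceil$ times. The slope moves by $O(n^{-c}\log n)$ in total, and at the end we use the crude bound $r\leq Cn$. It follows that $r\leq C$ on $I$. With \eqref{ebound} and \eqref{Zbound}, this proves the first two claims.

For the last one we may take $x=0$, by translation invariance. Let $y_0=\lfloor nv\rfloor$. Comparing the exit point $Z_n^\rb(0)$ with the competitor $Z_n^\rho$, and using \eqref{futurebound}, we find
$$\delta|Z_n^\rb(0)-y_0|\leq Q_{2\delta}(y_0)-H_n^\rho+\delta|Z_n^\rho-y_0|+2\,\Xi'(y_0)\,.$$
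By the bounds already proved, the right side has $L^p$ norm at most $C\sigma$.
\done

Replacing two paths by their pointwise minimum and maximum keeps the collected weights and does not increase the total horizontal length. Hence
\begin{equation}\label{monge}
L_n(x,y)+L_n(x',y')\geq L_n(x,y')+L_n(x',y)\,,\quad\mbox{for }x\leq x'\mbox{ and }y\leq y'\,.
\end{equation}

\noindent{\bf Proof of Theorem \ref{fluct}: upper bounds.\,}
After Lemma \ref{upper}, only the point-to-point time remains. Let $y=\lfloor nv\rfloor$ and
$$\bar L(x,x'):=L_n(x,x')+\rho(x'-x)-ng(\rho)\,.$$
Since $\bar L(0,y)\leq H_n^\rho-ng(\rho)$, it suffices to bound the lower tail of $\bar L(0,y)$.

Let $1\leq R\leq c\sigma$ and $\rho_\pm=\rho\pm R\delta$. Consider the optimal path from $(0,1)$ with slope $\rho_+$, and the optimal path into $(y,n)$, with a free start, with slope $\rho_-$. Denote their weights by $H^\pm$ and their displacements by $Z^\pm$. The model is invariant under rotation by a half turn, so Lemma \ref{upper} applies to both. By Lemma \ref{scales}, the event $\{Z^-\leq y\leq Z^+\}$ fails with probability at most $C_pR^{-\alpha p}$. On this event, \eqref{monge} with $x'=y-Z^-$ gives
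$$\bar L(0,y)\geq\bar L(0,Z^+)+\bar L(x',y)-\bar L(x',Z^+)\,.$$
By convexity of $g$, the first two terms are at least $H^\pm-ng(\rho_\pm)-R\delta|Z^\pm-nv|$. Moreover,
$$\bar L(x',Z^+)\leq H_n^\rho-ng(\rho)+\Xi(0)+\delta|x'|\,.$$
By \eqref{xi} and Lemmas \ref{scales} and \ref{upper}, each of these bounds has $L^p$ norm at most $C_pR^{1+1/\alpha}\sigma$. Therefore
$$\P\left(\bar L(0,y)<-R^{2+1/\alpha}\sigma\right)\leq C_pR^{-\alpha p}\,,\quad\mbox{for }1\leq R\leq c\sigma\,.$$
Here $p$ is arbitrary, and $\bar L(0,y)\geq-Cn\geq-\sigma^C$ deterministically. So all moments of $\bar L(0,y)/\sigma$ are bounded.
\done

\section{Local Comparison and Lower Bounds}
By \eqref{monge}, $Z_n^\rb(x)$ is nondecreasing in $x$. The local comparison lemma of \cite{CaPi,Pi} also holds here: if $x\leq x'$ and $Z_n^{\rb_1}(x')\leq Z_n^{\rb_2}(x)$, then
\begin{equation}\label{comparison}
L_n^{\rb_1}(x')-L_n^{\rb_1}(x)\leq L_n^{\rb_2}(x')-L_n^{\rb_2}(x)\,.
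\end{equation}
Indeed, call these exit points $y_1$ and $y_2$. The left side is at most $L_n(x',y_1)-L_n(x,y_1)$, the right side is at least $L_n(x',y_2)-L_n(x,y_2)$, and \eqref{monge} compares the two.

When $\rb_2-\rb_1$ is nondecreasing, \eqref{comparison} holds with no condition on the exit points. For if $y_1>y_2$, then
$$L_n^{\rb_2}(x')-L_n^{\rb_1}(x')\geq(\rb_2-\rb_1)(y_1)\geq(\rb_2-\rb_1)(y_2)\geq L_n^{\rb_2}(x)-L_n^{\rb_1}(x)\,.$$

The next lemma is the sandwich argument of \cite{Pi}, with flat profiles in place of equilibrium.

\begin{lem}\label{sandwich}
For all $\eta,M>0$ there is $c_0>0$ with the following property. For large $n$, $1\leq z\leq c_0\sigma^2$ and any profile $\rb$,
$$\P\left(\max_{0\leq x\leq z}\left|L_n^\rb(0)-L_n^\rb(x)+\rho x-X_{x,n}\right|>\eta\sqrt z\right)\leq\eta+\P\left(\max_{x\in\{0,z\}}|Z_n^\rb(x)-nv|>M\sigma^2\right)\,.$$
\end{lem}

\pf Let $\rho_\pm=\rho\pm R\delta$, and assume $z\leq\sigma^2$. By Lemmas \ref{scales} and \ref{upper}, we can fix $R$ so that
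$$Z_n^{\rho_-}(z)\leq nv-M\sigma^2\qquad\mbox{and}\qquad Z_n^{\rho_+}(0)\geq nv+M\sigma^2$$
with probability at least $1-\eta/2$. Let $G^\pm(x):=H_n^{\rho_\pm}(x)-H_n^{\rho_\pm}(0)+\rho_\pm x$ be the increments of the two flat profiles.

Suppose also that $Z_n^\rb(0)$ and $Z_n^\rb(z)$ are within $M\sigma^2$ of $nv$. By \eqref{comparison}, both $L_n^\rb(x)-L_n^\rb(0)$ and $\rho x-X_{x,n}$ lie in $[G^-(x),G^+(x)]$ for $0\leq x\leq z$. The function $G^+-G^-$ is always nondecreasing, and its mean at $z$ is $2R\delta z$. So it exceeds $\eta\sqrt z$ on $[0,z]$ with probability at most $2R\sqrt{c_0}/\eta$. This is less than $\eta/2$ for small $c_0$.
\done

\noindent{\bf Proof of Theorem \ref{fluct}: lower bounds.\,}
Apply Lemma \ref{sandwich} to the profile \eqref{future}, whose exit points are controlled by Lemma \ref{upper}. With the fourth moment bound in Proposition \ref{plane}(i), we find for every $\eta>0$ a $c_0>0$ such that
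\begin{equation}\label{stable}
\|X_{z,n'}-X_{z,n}\|_2\leq\eta\sqrt z\,,\quad\mbox{for all }n'>n\mbox{ and }z\leq c_0\sigma^2\,.
\end{equation}
By Proposition \ref{plane}(ii) and (iii), $\liminf_{n'}\E X_{z,n'}^2\geq cz$. Taking $\eta$ small, we conclude that
\begin{equation}\label{diffusive}
\E X_{z,n}^2\geq cz\,,\quad\mbox{for }1\leq z\leq c\sigma^2\,.
\end{equation}
Since $\E X_{z,n}^2\leq4\Var H_n^\rho$, this gives $\Var H_n^\rho\geq c\sigma^2$. Proposition \ref{plane}(i) with $p=2$, and \eqref{meet}, give $\E X_{z,n}^2\leq C(1+\E|Z_n^\rho-y_0|)$ for every $y_0$. This proves the bound for the exit point.

For the point-to-point time we split the environment into two halves, as is done for the Airy sheet in \cite{Pi}. Let $y=\lfloor nv\rfloor$, $m=\lfloor n/2\rfloor$ and $z=\lfloor c_0\sigma^2\rfloor$. Write
$$L_n(0,y)-L_n(z,y+z)=\left(\bar L(0,y)-\bar L(z,y)\right)-\left(\bar L(z,y+z)-\bar L(z,y)\right)\,.$$
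Use Lemma \ref{sandwich} for the narrow wedge at $y$, and then \eqref{stable} for the horizons $m<n$. Given $\eta>0$, for small $c_0$ the first bracket is within $\eta\sqrt z$ of $X_{z,m}$ with probability at least $1-\eta$. After a half turn, the second bracket is equally close to a copy $X^*$ of $X_{z,m}$ that depends on the last $m$ rows only.

The variables $X_{z,m}$ and $X^*$ are independent and centered. By \eqref{diffusive}, Proposition \ref{plane}(i) and the Paley--Zygmund inequality,
$$\P\left(|X_{z,m}-X^*|\geq c\sqrt z\right)\geq c\,,$$
where $c$ does not depend on $\eta$. For small $\eta$ it follows that $\E(L_n(0,y)-L_n(z,y+z))^2\geq cz$. These two passage times have the same law, and so $\Var L_n(0,y)\geq c\sigma^2$.
\done

\noindent{\bf Proof of Theorem \ref{local}.\,}
The first claim follows from Lemma \ref{sandwich}. For the flat profile, $\Delta_n^\rb(u)=-X_{\lfloor uz_n\rfloor,n}/\sqrt{z_n}$. Proposition \ref{plane}(i), stationarity and Kolmogorov's criterion give tightness, continuity of the limit points, and the upper bound on their increments. By uniform integrability, the zero mean and the lower bound \eqref{diffusive} pass to the limit.
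\done

\noindent{\bf Proof of Theorem \ref{cube}.\,}
By \eqref{scale}, $\sigma_n(\rho)\asymp n^{1/3}$ whenever
\begin{equation}\label{regular}
0<\liminf_{\delta\downarrow0}\frac{\mu(B(\rho,\delta))}\delta\leq\limsup_{\delta\downarrow0}\frac{\mu(B(\rho,\delta))}\delta<\infty\,.
\end{equation}
The map $g'$ is a homeomorphism. So, by Theorem \ref{fluct}, the first claim follows if every nondegenerate interval $I$ contains uncountably many slopes satisfying \eqref{regular}.

Call $\mu(K)/|K|$ the density of a dyadic subinterval $K$ of $I$. By doubling, the density changes by at most a factor $C$ from one generation to the next. Also by doubling, \eqref{regular} holds at the limit point of any nested dyadic sequence whose densities stay bounded away from $0$ and $\infty$.

If $\mu$ has a nonzero absolutely continuous part on $I$, then \eqref{regular} holds on a set of positive measure. Otherwise, the density $d_k$ of generation $k$ tends to $0$ Lebesgue almost everywhere, and to $\infty$ $\mu$-almost everywhere. Now $d_k$ is a martingale under Lebesgue measure, and $1/d_k$ is a martingale under $\mu$. By Doob's maximal inequality, every dyadic interval of density $d$ contains two nested sequences. Along one, the density stays below $3d$ and tends to $0$. Along the other, it stays above $d/3$ and tends to $\infty$.

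Follow the appropriate sequence until the density first reaches or crosses $1$. We arrive at an interval with density in $[1/C,C]$, and all intermediate densities are bounded above and below in terms of $d$. Repeat the procedure in both halves of this interval, and so on. This produces a binary tree of intervals, and the densities stay bounded away from $0$ and $\infty$ along every branch. Each point is the limit of at most two branches, so uncountably many slopes satisfy \eqref{regular}.

For Lebesgue almost every $v$, the monotone function $(g')^{-1}$ has a finite derivative at $v$. The lower inequality in \eqref{regular} then holds, and $\sigma_n(\rho)\geq cn^{1/3}$. This proves the second claim.

Finally, cover $I$ by consecutive intervals $K_i=[\rho_i,\rho_i+1/\sigma_n(\rho_i)]$. By doubling, $\sigma_n\asymp\sigma_n(\rho_i)$ on $K_i$, and hence
$$\int_{K_i}\sigma_n(\rho)^3\,d\rho\asymp\sigma_n(\rho_i)^2\asymp n\,\mu(K_i)\,.$$
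Summing over $i$ and applying Theorem \ref{fluct} gives the last claim.
\done

\end{document}
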